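\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\Lc}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\vp}{\varpi}
\newcommand{\la}{\lessapprox}
\newcommand{\dom}{\partial_\omega}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\diag}{\operatorname{diag}}
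\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Span}{\operatorname{span}}

\title{KAM for the beam equation on arbitrary three-dimensional manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on any compact Riemannian manifold of dimension three, with or without boundary, and for almost every multiplicative potential, the autonomous cubic beam equation has small quasi-periodic solutions with any number of frequencies. The only information used about the spectrum of the Laplacian is Weyl's law with its sharp remainder.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

KAM theory for Hamiltonian PDEs began in one space dimension \cite{Kuk,Way,CW}, where the linear frequencies are well separated. In higher dimension it was first developed on the torus, by Bourgain \cite{B98,B05}, Eliasson and Kuksin \cite{EK}, and Berti and Bolle \cite{BB12,BB20}. For the beam equation on the torus see \cite{GY,EGK}. Gr\'ebert \cite{G} went beyond the Fourier setting by treating the Klein--Gordon equation on $\mathbb S^2$ and a regularized equation with harmonic potential on $\R^2$. Gr\'ebert and Paturel \cite{GP} then treated $\mathbb S^d$. Quasi-periodic solutions are also known on compact Lie groups and homogeneous spaces \cite{BCP}, in particular for the forced beam equation \cite{CGJL}. Very recently Dong \cite{D} constructed them for the Klein--Gordon equation on the disk with two forcing frequencies.

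Each of these multidimensional results relies on an explicit description of the spectrum. For long but finite times, Bambusi, Bernier, Gr\'ebert and Imekraz \cite{BBGI} have removed all assumptions on the closed manifold. It is natural to ask whether invariant tori also exist in the absence of any symmetry or integrability. We show that they do for the beam equation
\begin{equation}\label{beam}
u_{tt}+\Delta^2u+V(x)u+u^3=0,\qquad t\in\R,\ x\in M,
\end{equation}
where $M$ has dimension three. If $M$ has a boundary, we impose $u=\Delta u=0$ on it.

\medskip

Let us explain the difficulty. Denote by $\mu_j^2$ the eigenvalues of $\Delta^2+V$. Linearizing \eqref{beam} at a small quasi-periodic function of frequency $\om\in\R^n$ gives an operator on the lattice $\Z^n$ of time harmonics, with diagonal entries $\mu_j\pm\om\cdot\ell$. The method of \cite{G,GP} needs the $\mu_j$ to form separated clusters. Bourgain's method needs the \emph{singular} sites $\ell$, where a diagonal entry is smaller than the perturbation, to form only short chains. On a general manifold we only know that an interval of length $\La^{1/2}$ near $\La$ contains $O(\La)$ frequencies. These could be evenly spread over a unit interval. Their spacing $1/\La$ would then have the same order as the perturbation, and singular sites would not be rare.

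Our first ingredient comes from \cite{G}: we measure the Hessian of the nonlinearity in Hilbert--Schmidt norm. This suits dimension three, where $\sum\mu_j^{-2}$ converges although $\sum\mu_j^{-1}$ does not. It allows us to replace singular sites by a much sparser family of resonant \emph{bonds}.

The second ingredient is the main point of the paper. Since $\om$ has only $n$ components, resonances at different sites are far from independent, and excluding long chains of bonds is a problem of Kakeya type. We solve it by elementary incidence geometry. A chain can leave a plane only at very few places, it cannot join many of these places, and it cannot stay long in one plane.

The third ingredient is to absorb the time average of $3u^2$ into the potential, as in Wick ordering (compare \cite{B96}). This keeps the spectrum fixed while $\om$ varies, which the counting requires. It also makes the twist matrix diagonal. We return to \eqref{beam} by a change of variables in the space of potentials.

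\medskip

We now state the result. Fix an integer $r\ge2$. Let $\tilde M$ be a closed three-dimensional Riemannian manifold containing $M$, for instance a flat torus if $M$ is a Euclidean domain. Let $(\psi_i)$ be a real orthonormal basis of $L^2(\tilde M)$ with $-\Delta\psi_i=\lambda_i\psi_i$. We denote by $\PP$ the law of
$$V=\sum_i g_i(1+\lambda_i)^{-(r+2)/2}\psi_i,$$
where the $g_i$ are independent standard Gaussian variables. It is a probability measure with full support on $H^r(\tilde M)$. Let $\varphi_j$ be real orthonormal eigenfunctions of $\Delta^2+V$ on $M$.

\begin{theorem}\label{thm1}
Let $M$ be any smooth compact connected Riemannian manifold of dimension three, with or without boundary. For $\PP$-almost every $V$ such that $\Delta^2+V>0$, and for every finite set of modes $\A$, of cardinality $n\geq1$, there are a constant $C$, a sequence of values of $\eps$ tending to $0$, and compact sets
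$$\D_\eps\subset[1,2]^\A,\qquad \meas\D_\eps\to1,$$
with the following property. For each $I\in\D_\eps$ there are $U\in C^\infty(\T^n,H^{r+4}(M))$ and $\om\in\R^n$ satisfying
$$\sup_\theta\Big\|U(\theta)-\sum_{j\in\A}\sqrt{\eps I_j}\,\cos\theta_j\,\varphi_j\Big\|_{H^{r+4}}\le C\eps^{3/2},$$
$$|\om_j-\mu_j|\le C\eps\quad(j\in\A),\qquad |\om\cdot\ell|\ge\eps|\ell|^{-n}\quad(\ell\in\Z^n\setminus0),$$
such that $u(t)=U(\theta+t\om)$ solves \eqref{beam} for every $\theta$. The map $I\mapsto(U,\om)$ is injective.
\end{theorem}

The equation is autonomous and local, the potential is fixed and need not be small, and the only parameters are the actions $I$. The theorem covers every smooth bounded domain of $\R^3$ and every closed three-manifold, whatever its geodesic flow. We know of no earlier KAM result in this generality. Almost sure results with respect to a Gaussian potential were recently obtained in dimension one \cite{DJY}.

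\begin{remark}
Unlike \cite{G,GP}, we do not prove linear stability. We also do not treat every potential, and our counting is not strong enough for the Klein--Gordon equation on a general surface.
\end{remark}

Section 2 states a KAM theorem for the renormalized equation, and Section 3 deduces Theorem \ref{thm1} from it. Section 4 bounds the chains. Section 5 solves the linearized equation, and Section 6 carries out the iteration. The last two sections adapt known ideas: the multiscale analysis of \cite{B98,BB12}, the variation of eigenvalues under dilation of $\om$ from \cite{BB12}, and the symplectic reduction of \cite{LGJV,BB15}. We prove everything in the form that we need.

\section{Setting and KAM theorem.}

\noindent{\bf Notations.} We write $\dom=\om\cdot\nabla_\theta$, and $\av f$ for the average of $f$ over $\T^n$. We set $B_N=\{\ell\in\Z^n:|\ell|\le N\}$. A function on $\T^n$ has \emph{degree at most $N$} if its Fourier coefficients are supported in $B_N$. It is \emph{even} if it is real and invariant under $\theta\mapsto-\theta$.

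\smallskip
\noindent{\bf Linear spaces.} Let $X^j$ be the Sobolev scale associated with $(1-\Delta)^{j/2}$, with Dirichlet conditions if $\partial M\neq\emptyset$. For $W\in H^r$ such that $A=\Delta^2+W>0$, we put $\Om=A^{1/2}$. From now on $\mu_j$ and $\varphi_j$ are the eigenvalues and eigenfunctions of $\Om$. For $|j|\le4$, the scale associated with $\Om^{j/2}$ coincides with $X^j$. We use the norms
$$\|u\|_q=\sum_\ell(1+|\ell|)^q\|u_\ell\|_{X^3},\qquad |f|_q=\sum_\ell(1+|\ell|)^q\|f_\ell\|_{X^{-1}},$$
and $[u]_q$ for the same norm built on $X^1$. We also write $|\cdot|_q$ for functions with values in other Hilbert spaces, when the space is clear. Recall that in dimension three $H^2$ is an algebra of bounded functions acting on $X^{\pm1}$, and that $X^1\subset L^6$.

\smallskip
\noindent{\bf The renormalized equation.} For $I\in[1,2]^n$ we define $\om=\om(I,W)$ and $u_*$ by
\begin{equation}\label{om}
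\om_j=(\mu_j^2-\eps c_jI_j)^{1/2},\quad c_j=\frac34\int_M\varphi_j^4,\qquad u_*=\sum_{j\in\A}\sqrt{I_j}\cos\theta_j\,\varphi_j.
\end{equation}
We look for even solutions of
\begin{equation}\label{F}
F(u):=\eps^{-1}(\dom^2u+Au)+\mathcal N(u)=0,\qquad \mathcal N(u)=u^3-3\av{u^2}u.
\end{equation}

\subsection{Hypotheses on the spectrum.}
Let $\K\subset H^r(\tilde M)$ be a compact set of potentials $W$ with $A>0$. We assume that the $\varphi_j$, $j\in\A$, are chosen smoothly in $W$ near $\K$, and that the following hold on $\K$.

\smallskip
\noindent{\bf Hypothesis A1 -- Asymptotics.} For $t\ge1$, the interval $[t,t+t^{1/2}]$ contains at most $Ct$ of the $\mu_j$.

\smallskip
\noindent{\bf Hypothesis A2 -- Non resonance.} The $\mu_j$ are linearly independent over $\mathbb Q$. In particular they are simple.

\smallskip
By compactness, each nontrivial integer combination of the $\mu_j$ is bounded away from zero on $\K$. All estimates below are uniform on $\K$.

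\subsection{The KAM theorem.}
\begin{theorem}\label{main}
For small $\eps$ there is a compact set $\mathcal G_\eps\subset[1,2]^n\times\K$ such that
$$\inf_{W\in\K}\meas\{I:(I,W)\in\mathcal G_\eps\}\to1\quad\text{as }\eps\to0,$$
and such that the following holds. For $(I,W)\in\mathcal G_\eps$ we have
\begin{equation}\label{dio}
|\om\cdot\ell|\ge\eps|\ell|^{-n}\qquad(\ell\ne0),
\end{equation}
and \eqref{F} has an even solution $u\in C^\infty(\T^n,H^{r+4})$. In $C^0(\T^n,H^{r+4})$, this solution satisfies $u=u_*+O(\eps)$ and is Lipschitz in $(I,W)$, uniformly in $\eps$.
\end{theorem}

\section{Application to the beam equation.}

\begin{lemma}\label{hyp}
Hypothesis A1 holds uniformly for $W$ bounded in $H^r$. Hypothesis A2 holds for $\PP$-almost every $W$ with $A>0$.
\end{lemma}
\begin{proof}
The number of eigenvalues of $-\Delta$ below $t$ is $ct^{3/2}+O(t)$, by H\"ormander \cite{H} on closed manifolds and by Seeley \cite{S} for the Dirichlet problem. By the min-max principle, $\mu_j$ differs from the $j$-th of these eigenvalues by $O(1)$. This gives A1.

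Suppose that $A$ has a multiple eigenvalue. Multiplication by some $\psi_i$ is not scalar on the eigenspace. Otherwise two orthonormal eigenfunctions would satisfy $\varphi\varphi'=0$ and $\varphi^2=\varphi'^2$, which is impossible. So two distinct analytic eigenvalue branches cross at $W$ along the line $W+\R\psi_i$. A line contains only countably many such crossings. By Fubini's theorem the spectrum is almost surely simple.

Finally, for a simple spectrum, the analytic functions $t\mapsto(\mu_j^2+t)^{1/2}$ have distinct branch points and so are linearly independent. Each integer relation therefore holds for only countably many constant shifts of $W$. We apply Fubini's theorem again.
\end{proof}

The next lemma is an elementary form of the change of variables of Ramer \cite{R}.

\begin{lemma}\label{gauss}
Let $G$ be a compact subset of $\K$. Let $h:G\to H^{r+4}(\tilde M)$ have supremum and Lipschitz constant at most $\delta\le1/2$. Then $\PP((\mathrm{Id}+h)G)\ge e^{-C\delta}\PP(G)$.
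\end{lemma}
\begin{proof}
Extend $h$ to $H^r$ by Kirszbraun's theorem. Let $\pi_k$ be the projection on the first $k$ functions $\psi_i$. The map $\mathrm{Id}+\pi_kh$ preserves each affine space parallel to the range of $\pi_k$, and is bi-Lipschitz there. The embedding $H^{r+4}\subset H^r$ is trace class, because $\sum(1+\lambda_i)^{-2}<\infty$. Hence the Jacobian is at least $e^{-C\delta}$. On $G$ the Gaussian density is multiplied by
$$\exp\big(-(W,\pi_kh)_{H^{r+2}}-\tfrac12\|\pi_kh\|^2_{H^{r+2}}\big)\ge e^{-C\delta},$$
since $|(W,\pi_kh)_{H^{r+2}}|\le\|W\|_{H^r}\|h\|_{H^{r+4}}$. This proves the bound for $\pi_kh$. As $k\to\infty$, the sets $(\mathrm{Id}+\pi_kh)G$ lie in arbitrarily small neighbourhoods of the compact set $(\mathrm{Id}+h)G$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Lemma \ref{hyp} and inner regularity, countably many sets $\K$ as in Section 2 cover almost all potentials with $A>0$. Fix one of them. Let $\mathrm{Ext}:H^{r+4}(M)\to H^{r+4}(\tilde M)$ be a bounded linear extension operator. For $(I,W)\in\mathcal G_\eps$ put
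$$U=\sqrt\eps\,u,\qquad V=W-3\eps\,\mathrm{Ext}\av{u^2}.$$
Then \eqref{F} says that $U(\theta+t\om)$ solves \eqref{beam} with potential $V$.

For each $I$, Lemma \ref{gauss} applies with $\delta=C\eps$. So the compact set of pairs $(I,V)$ obtained in this way has measure at least $\PP(\K)-o(1)$. All these $V$ lie within $C\eps$ of $\K$, and that neighbourhood has measure $\PP(\K)+o(1)$. If $\D_\eps(V)$ denotes the section at $V$, we get
$$\int_\K\big(1-\meas\D_\eps(V)\big)\,d\PP(V)\to0.$$
Along a subsequence, $\meas\D_\eps(V)\to1$ for almost every $V\in\K$. The estimates follow from $\|W-V\|_{H^r}\le C\eps$. Lastly, $V$ and $U$ determine $W$ on $M$, and then $\om$ determines $I$ by \eqref{om}.
\end{proof}

\section{Chains of resonant bonds.}

This section is purely combinatorial. Let $\La$ be large, let $\kappa>0$ be small, and put
$$p=\La^{-1/2},\qquad\eta=p^3,\qquad R=\La^\kappa.$$
A \emph{window} is an interval of length $(p\eps)^{-1}$. A \emph{cell} is an interval $[i\eta,(i+1)\eta)$ with $i\in\Z$. Let $\B\subset\R^2$ be a union of products of two cells such that
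\begin{equation}\label{B}
\B\subset[0,9\La/\eps]^2,\qquad\meas\big(\B\cap(\mathcal J\times\mathcal J')\big)\le R^2p^2\quad\text{for all windows }\mathcal J,\mathcal J'.
\end{equation}
The parameter $\vp$, which will be $\om/\eps$, ranges over a box $\mathcal Q\subset\R^n$ with sides at most $C$, on which $|\vp|\le C/\eps$.

Given $t\in\R$, put $t_\ell=t+\vp\cdot\ell$. A \emph{bond} with \emph{origin} $\ell$ is a segment $[\ell,\ell+e]$ with $\ell,e\in\Z^n$, $0<|e|\le R$ and $(t_\ell,t_{\ell+e})\in\B$. A \emph{chain} is a finite sequence of bonds whose consecutive origins are at distance at most $R$. Its diameter is that of its set of origins. A \emph{run} is a chain contained in a line. Bonds are called parallel or skew when the lines that carry them are.

\begin{proposition}\label{chains}
There is $\kappa\in(0,1/4)$, depending only on $n$, such that the following holds for large $\La$, uniformly in $\eps\le1$. For $\vp$ outside a subset of $\mathcal Q$ of measure at most $C/R$, and for every $t\in\R$, every chain has diameter less than $\La^{0.7}$.
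\end{proposition}

\begin{proof}
We write $a\la b$ if $a\le R^{C'}b$ with $C'$ depending only on $n$. We choose $\kappa$ at the end, so that these factors are absorbed by any fixed power of $\La$ that we gain. ``For most $\vp$'' means outside a set of measure $C/R$. By Markov's inequality, any family of $\la1$ bounds that hold after integration in $\vp$ holds for most $\vp$, with $\la$ in place of $\le$. We often use
$$\meas\{\vp\in\mathcal Q:|\vp\cdot\ell-a|\le\delta\}\le C\delta/|\ell|.$$
A \emph{short plane} is a subspace spanned by at most two integer vectors of norm at most $R$.

\smallskip
\noindent\emph{Step 1: the number of bonds.}
Let $\B^+$ be the $R^4\eta$-neighbourhood of $\B$. Its measure in a product of two windows is $\la p^2$. Put
$$Q_e(\vp)=\{t:(t,t+\vp\cdot e)\in\B\},$$
and define $Q_e^+$ in the same way with $\B^+$. For $|e|\le R$, the number $|\vp\cdot e|$ is less than the length of a window. So only $C/p$ products of windows are involved, and $\int\meas Q_e^+\,d\vp\la p$. Thus for most $\vp$,
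\begin{equation}\label{s1}
\meas Q^+_e\la p,\qquad|\vp\cdot e|^{-1}\la1\qquad(0<|e|\le R).
\end{equation}

\smallskip
\noindent\emph{Step 2: for most $\vp$, all runs have diameter at most $L_1$, where $L_1\la1/p$.}
This is C\'ordoba's argument \cite{C}. Fix a primitive direction $e$. The runs parallel to $e$ depend only on $\alpha=\vp\cdot e$. Take an interval of length $\eta$ containing a value of $\alpha$ for which \eqref{s1} holds. As $\alpha$ ranges over it, the numbers $t_\ell$ at the origins of such runs stay in a fixed family of $\la p/\eta=p^{-2}$ cells.

Let $1/p\le L\le\La$. Suppose that $k$ values of $\alpha$ in this interval, pairwise $\eta/L$ apart, each admit a run of diameter between $L$ and $2L$. Each run meets at least $L/R$ cells. If the runs for $\alpha\neq\alpha'$ share two cells, then $|j\alpha-j'\alpha'|\le2\eta$, where $j$ and $j'$ count the steps $e$ between the corresponding origins. Since $L\eta\ll|\alpha|$, we have $j=j'$, and so $|j|\le2\eta/|\alpha-\alpha'|$. The two runs therefore share at most $1+2\eta/|\alpha-\alpha'|$ cells. Summing over pairs and using the Cauchy--Schwarz inequality gives $(kL/R)^2\la p^{-2}kL$, that is $k\la p^{-2}/L$.

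So runs of diameter at least $L$ occur only for a fraction $\la(pL)^{-2}$ of the interval. This proves the claim.

\smallskip
\noindent\emph{Step 3: anchors are rare.}
Let $e$ be primitive with $|e|\le R$. A site $\ell$ is an \emph{$e$-anchor} if there are three bonds, not necessarily distinct, with origins
$$\ell+v_1,\qquad\ell+v_2,\qquad\ell+ke+v_3,\qquad\text{where }|v_i|\le2R^3,\ |k|\le L_1,$$
such that either the first and the third are skew, or all three are parallel and not in one plane. This is a condition of the form $t_\ell\in P_e(\vp)$. Define $P_e^+$ in the same way with $\B^+$. We claim that for most $\vp$,
\begin{equation}\label{s3}
\meas P^+_e\la\eta\quad\text{for all }e.
\end{equation}

Fix integer vectors $e',e'',v$ of norm $\la1$. Consider the images of Lebesgue measure on the set \eqref{s1} under
$$\vp\mapsto\big(\vp\cdot e',\ \vp\cdot e'',\ \vp\cdot(ke+v)\big),$$
for those $|k|\le L_1$ for which the three vectors are independent. \emph{The sum of their densities is $\la1$.} Indeed, each density is at most $C/|e'\wedge e''\wedge(ke+v)|$. If $e\notin\Span(e',e'')$, this is $\la1/(1+|k|)$. If $e\in\Span(e',e'')$, the first two coordinates determine $\vp\cdot e$, while $\vp\cdot v$ ranges over an interval of length $\la1$. By \eqref{s1}, a given point is then reached for only $\la1$ values of $k$.

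For a skew pair, take for $e',e''$ the two bond vectors, and $v=v_3-v_1$. The values of $t_\ell$ and $t_{\ell+e'}$ at the first bond, and the two values at the other, become independent variables of integration. The first pair ranges over a part of $\B^+$ of measure $\la p$. The second stays within $\la1$ windows of the first, because $L_1\la1/p$. It therefore ranges over a part of measure $\la p^2$. The contribution to $\int\meas P_e^+\,d\vp$ is $\la p^3=\eta$.

For a parallel triple, take for $e'$ the common primitive direction, $e''=v_2-v_1$ and $v=v_3-v_1$. Once $\vp\cdot e'$ is fixed, the values at the three origins are independent variables. By \eqref{s1}, each ranges over a set of measure $\la p$. The contribution is again $\la p^3$. This proves \eqref{s3}.

If $\xi\perp e$ and $|\xi|\le\eta$, every cell meeting $P_e(\vp+\xi)$ is contained in $P_e^+(\vp)$. By \eqref{s3}, all these sets together meet only $\la1$ cells.

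\smallskip
\noindent\emph{Step 4: counting pairs.}
Let $G$ be the set of $\vp$ retained so far, and let $\mathcal V$ be a subspace of $\R^n$. Let $P(\vp),P'(\vp)\subset\R$ be sets with the following property: for $\vp\in G$, the sets $P(\vp+\xi)$ and $P'(\vp+\xi)$, with $\xi\perp\mathcal V$ and $|\xi|\le\eta$, meet at most $n_0$ cells in all. Let $\mathcal X\subset\Z^n$ be finite, and let $\Sigma$ be the sum of $|\ell|^{-1}$ over the nonzero $\ell\in\mathcal X-\mathcal X$.

For $L\ge1$, let $\mathsf n(\vp)$ count the triples $(\mathsf c,\mathsf c',\ell)$ in which $\mathsf c$ and $\mathsf c'$ are cells meeting $P(\vp)$ and $P'(\vp)$, and
$$\ell\in\mathcal X,\qquad L\le\dist(\ell,\mathcal V)\le2L,\qquad(\mathsf c+\vp\cdot\ell)\cap\mathsf c'\ne\emptyset.$$
Then, after removing from $G$ a set of measure $\delta$,
\begin{equation}\label{s4}
\int_G\mathsf n\,d\vp\le Cn_0^2\big(L^{-1}+\eta\Sigma/\delta\big).
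\end{equation}

Indeed, outside a set of measure $\delta$, at most $CL\eta\Sigma/\delta$ nonzero $\ell\in\mathcal X-\mathcal X$ satisfy $|\vp\cdot\ell|\le6L\eta$. Fix such a $\vp\in G$ and two cells. At most $1+CL\eta\Sigma/\delta$ vectors $\ell$ can be counted at some point $\vp+\xi$. Each of them is counted for a fraction at most $C/L$ of the $\xi$. Covering each section of $G$ parallel to $\mathcal V^\perp$ by such balls, with bounded overlap, gives \eqref{s4}. We use this estimate twice, with $\delta^{-1}\la1$.

First take $P=P_e$, $P'=P_{e'}$ and $\mathcal V=\Span(e,e')$, so that $n_0\la1$. Let $\mathcal X$ be the set of points of $B_{2\La^{0.7}}$ within $2L_0$ of $\R e+\Pi$, where $\Pi$ is a short plane. Then $\Sigma\la L_0^n\La^{1.4}$. We sum \eqref{s4} over $e,e',\Pi$ and dyadic $L\ge L_0$. The result is $\la L_0^{-1}+L_0^n\La^{-0.1}$. We can therefore fix $L_0$ with $2R^3\le L_0\la1$ such that for most $\vp$:
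\begin{itemize}
\item[(a)] if $\ell$ is an $e$-anchor, $\ell'$ is an $e'$-anchor, $|\ell'-\ell|\le2\La^{0.7}$, and $\ell'-\ell$ is within $2L_0$ of $\R e+\Pi$ for a short plane $\Pi$, then $\ell'-\ell$ is within $L_0$ of $\Span(e,e')$.
\end{itemize}
A union bound, of size $\la\eta\La^{0.7}$, also gives for most $\vp$:
\begin{itemize}
\item[(b)] $|\vp\cdot\ell|>\eta$ for all nonzero $\ell\in B_{2\La^{0.7}}$ within $L_0$ of a short plane.
\end{itemize}

Next take $P=P'=\bigcup_eQ_e$ and $\mathcal V=\{0\}$, so that $n_0\la\La$. Put $L=2\La^{0.68}$, and let $\mathcal X$ be the intersection of $B_{2L}$ with a short plane. Then $\Sigma\la L$, and \eqref{s4} gives $\mathsf n\la\La^{1.32}$ for most $\vp$.

A chain contained in a plane is parallel to a short plane. Suppose that it reaches distance $3L/2$ from its first origin. Then it has at least $L/(8R)$ distinct origins within $L/4$ of the first, and as many at distance between $5L/4$ and $3L/2$. By (b), distinct origins among these give distinct cells. Hence $\mathsf n\ge\La^{1.36}/(16R^2)$, a contradiction. So for most $\vp$:
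\begin{itemize}
\item[(c)] a chain contained in a plane has diameter at most $6\La^{0.68}$.
\end{itemize}

\smallskip
\noindent\emph{Step 5: conclusion.}
Suppose that there is a chain $\beta_1,\beta_2,\dots$, with origins $\ell_1,\ell_2,\dots$, of diameter at least $\La^{0.7}$. By truncation we may assume that the diameter is at most $2\La^{0.7}$. Let $e_i$ be the primitive direction of $\beta_i$. We claim that for each $i$, either the rest of the chain stays within $7\La^{0.68}$ of $\ell_i$, or there is $i'>i$ such that:
\begin{itemize}
\item the origins $\ell_i,\dots,\ell_{i'}$ lie within $7\La^{0.68}$ of $\ell_i$;
\item $\ell_{i'}-\ell_i$ is within $2R^3$ of a short plane containing $e_i$;
\item $\ell_{i'}$ is an $e_{i'}$-anchor.
\end{itemize}

Let $j$ be maximal such that $\beta_i,\dots,\beta_j$ lie in a plane. These bonds are controlled by (c), so we may assume that $\beta_{j+1}$ exists. If it is skew to $\beta_j$, take $i'=j+1$.

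Otherwise $\beta_i,\dots,\beta_j$ are not collinear, by maximality. Let $\beta_k$ be the last of them that is not on the line of $\beta_j$. The three lines carrying $\beta_k,\beta_j,\beta_{j+1}$ do not lie in one plane. If $\beta_k$ and $\beta_{j+1}$ are skew, or if the three lines are parallel, take $i'=j$. This site is an anchor because $\beta_{k+1},\dots,\beta_j$ is a run.

In the remaining case the three lines are pairwise coplanar, and so they pass through a common point $z$. When two consecutive bonds lie on distinct lines through $z$, both origins are within $R^3$ of $z$. This applies to $\ell_k,\ell_j,\ell_{j+1}$. By Step 2, the chain stays within $L_1+R^3$ of $z$ as long as its lines pass through $z$. If it ends in this way, the first alternative holds. Otherwise consider the first later bond whose line misses $z$. It is skew to one of the three lines, since those lines do not all lie in the plane spanned by it and $z$. Take for $i'$ the first index of the run that precedes this bond. Then $\ell_{i'}$ is within $R^3$ of $z$ and is an $e_{i'}$-anchor. The claim is proved.

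Iterating the claim, we obtain anchors $o_1,o_2,\dots$ with directions $e^1,e^2,\dots$. At least $\La^{0.02}/C$ of these anchors are distinct. By (a) and induction on $j$, for all $i\le j$ the vector $o_j-o_i$ is within $L_0$ of $\Span(e^i,e^j)$. Indeed, if this holds for $j$, then $o_{j+1}-o_i$ is within $2L_0$ of $\R e^i+\Pi$, where $\Pi$ is a short plane containing $e^j$.

By (b), the numbers $t_{o_i}$ at distinct anchors therefore lie in distinct cells. But Step 3 allows only $\la1$ such cells. For small $\kappa$ this is a contradiction.
\end{proof}

\section{Homological equation.}

We fix the exponents
$$n_1=2n+6,\quad\tau_1=n(n_1+1)+1,\quad\tau=\tau_1+n+3,\quad\nu=\tau+2n+3,$$
$$S=100(\tau^2+r),\qquad s=4S/\kappa.$$
A \emph{scale} is a power of $4$. We take a large scale $\bar N$, and then $\eps$ small depending on $\bar N$. Constants $C$ depend on neither of them.

\subsection{The first approximation.}
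In the next lemma, $O(\cdot)$ refers to the norms of any fixed index.

\begin{lemma}\label{first}
There is a linear map $T_0$ on even functions $g$ of degree at most $9$ such that $T_0g$ has degree at most $\max(3,\deg g)$, $\|T_0g\|_0\le C|g|_0$, and
$$F'(u)T_0g=g+O(\eps|g|_0)\quad\text{whenever }u=u_*+O(\eps).$$
Moreover there is an even $u_0$ of degree at most $9$ with $u_0=u_*+O(\eps)$ and $F(u_0)=O(\eps^2)$. These two bounds also hold for the Lipschitz constants in $(I,W)$.
\end{lemma}
\begin{proof}
Let $\om^0=(\mu_j)_{j\in\A}$, and let $\mathcal R$ be spanned by the functions $\cos\theta_j\,\varphi_j$, $j\in\A$. By A2, the operator $\partial_{\om^0}^2+A$ is invertible on even functions of bounded degree orthogonal to $\mathcal R$.

For $u=\sum b_j\cos\theta_j\,\varphi_j$, the coefficient of $\cos\theta_j$ in $\mathcal N(u)$ is $-\frac34b_j^3\varphi_j^3$, because the cross terms cancel. So the projection of $F(u)$ on $\mathcal R$ has components $c_j(I_jb_j-b_j^3)$. Hence $F(u_*)\perp\mathcal R$, and the compression of $F'(u_*)$ to $\mathcal R$ is the invertible matrix $\diag(-2c_jI_j)$.

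Choose $h_0\in\mathcal R$ with $g-F'(u_*)h_0\perp\mathcal R$, and put
$$T_0g=h_0+\eps(\partial^2_{\om^0}+A)^{-1}\big(g-F'(u_*)h_0\big).$$
Then $u^1=u_*-T_0F(u_*)$ satisfies $u^1=u_*+O(\eps)$ and $F(u^1)=O(\eps)$. We take $u_0=u^1-T_0F(u^1)$. All these expressions are smooth in $(\eps,I,W)$ up to $\eps=0$.
\end{proof}

\subsection{The normal operator.}
Let $\Pi$ now denote the orthogonal projection on the modes $j\notin\A$. Put $\mathcal E=(\Pi L^2)^2$, complexified, and $J(z_1,z_2)=(z_2,-z_1)$. On sequences $w:\Z^n\to\mathcal E$, and for $\sigma\in\R$, consider
$$(\Lc(\sigma)w)_\ell=D_\ell w_\ell+\sum_{\ell'}K_{\ell-\ell'}w_{\ell'},\qquad D_\ell=\eps^{-1}\big(\Om+iJ(\sigma+\om\cdot\ell)\big).$$
The eigenvalues of $D_\ell$ are $\eps^{-1}(\mu_j\pm(\sigma+\om\cdot\ell))$. We call $|\sigma+\om\cdot\ell|$ the \emph{energy} of the site $\ell$. We say that $K$ is \emph{admissible} if $K_{-\ell}=K_\ell^*$ and
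\begin{equation}\label{adm}
K_\ell=\diag(\Om^{-1/2}\Pi a_\ell\,\Om^{-1/2},0)+K'_\ell,\qquad a_0=0,
\end{equation}
$$\sum_\ell(1+|\ell|)^s\big(\|a_\ell\|_{H^2}+\|\Om K'_\ell\Om\|\big)\le C.$$
Here $a_\ell$ is a function on $M$, acting by multiplication. In the rest of this section $K$ is admissible.

\begin{definition}
The number $\sigma$ is \emph{$N$-regular} if there is a linear map $f\mapsto w$, from sequences supported in $B_N$ to sequences supported in $B_{3N}$, such that
$$|w|_0\le N^\tau|f|_0,\qquad|\Lc(\sigma)w-f|_0\le N^{-S}|f|_0.$$
\end{definition}

We use the following Neumann series twice. Suppose that on a finite set $\mathcal U$ we have $|D_\ell|\ge\delta$ and
\begin{equation}\label{neu}
\big\||D_\ell|^{-1/2}K_{\ell-\ell'}|D_{\ell'}|^{-1/2}\big\|\le k_{\ell-\ell'},\qquad\sum_\ell(1+|\ell|)^sk_\ell\le\tfrac12.
\end{equation}
Let $f$ be supported at distance at least $\rho$ from the complement of $\mathcal U$. Invert the restriction of $\Lc$ to $\mathcal U$, and extend the solution $w$ by zero. Then
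\begin{equation}\label{neu2}
|w|_0\le2\delta^{-1}|f|_0,\qquad|\Lc w-f|_0\le C\delta^{-1}\rho^{-s}|f|_0.
\end{equation}

\subsection{High energies.}
Fix a large dyadic $\La$, and let $p,\eta,R$ be as in Section 4. Put $\pi_{jk}=\|\varphi_j\varphi_k\|^2_{(H^2)^*}$. If $(b_i)$ is an orthonormal basis of $H^2(M)$, then $\sum_ib_i^2$ is bounded, by the Sobolev embedding. Hence
\begin{equation}\label{HS}
\Big|\int_Ma\varphi_j\varphi_k\Big|^2\le\|a\|_{H^2}^2\pi_{jk},\qquad\sum_k\pi_{jk}=\int_M\sum_ib_i^2\varphi_j^2\le C.
\end{equation}
Using only the modes with $\La/8\le\mu_j,\mu_k\le8\La$, define
$$\Xi(t,t')=\La^{-2}\sum_{j,k}\pi_{jk}\,g\Big(t-\frac{\mu_j}\eps\Big)g\Big(t'-\frac{\mu_k}\eps\Big),\qquad g(t)=\frac1{(\eta+|t|)(1+|t|)}.$$
Let $E$ be the union of the cells within $\eta$ of one of these $\mu_j/\eps$. Let $\B$ be the union of $E\times E$ and of the products of cells in $[0,9\La/\eps]^2$ that meet $\{\Xi\ge1/R\}$.

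By A1, the measure of $E$ in a window is at most $C\La\eta=Cp$. By A1 and \eqref{HS}, the integral of $\Xi$ over a product of windows is at most $C\La^{-1}\log^2\La$. Moreover $\Xi$ varies by a bounded factor on a product of cells. So \eqref{B} holds. The set $\B$ depends on $W$ but not on $I$ or $K$; this is the purpose of the renormalization. We impose:
\begin{itemize}
\item[(C)] the conclusion of Proposition \ref{chains} holds at $\vp=\om/\eps$ for all dyadic $\La\ge\bar N^{1/(2\tau)}/4$.
\end{itemize}
The map $I\mapsto\vp$ is bi-Lipschitz. So (C) removes a set of $I$ whose measure tends to $0$ as $\bar N\to\infty$. The same is true of \eqref{dio}, which holds automatically for $|\ell|\le\bar N$ by A2.

Put $t_\ell=(\sigma+\om\cdot\ell)/\eps$, and suppose that it is positive. The negative case follows by changing the signs of $\sigma$ and $\ell$. Call $\ell$ \emph{singular} if $t_\ell\in E$ or if $\ell$ is the origin of a bond. Of two distinct singular sites at distance at most $R$, at least one is the origin of a bond, since $E\times E\subset\B$. Therefore, under (C), a sequence of singular sites with steps at most $R/2$ has diameter at most $2\La^{0.7}$.

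\begin{lemma}\label{high}
Let $\mathcal U$ have diameter at most $R$ and consist of nonsingular sites with energy in $[\La/2,4\La]$. Then \eqref{neu} holds on $\mathcal U$, with $\delta=\eta$.
\end{lemma}
\begin{proof}
We have $|D_\ell|\ge\eta$ because $t_\ell\notin E$. Let $P_\ell$ be the spectral projection of $D_\ell$ on $[-1,1]$, and put $G_\ell=|D_\ell|^{-1/2}\Om^{-1/2}$. Separating the modes with $\mu_j\le\La/4$ from the others gives
$$\|G_\ell(1-P_\ell)\|\le C\La^{-1/2},\qquad\|G_\ell P_\ell\|\le C\La^{1/4},\qquad\|G_\ell\Om^{-1/2}\|\le C\La^{-1/4}.$$
So $K'$, and every term containing $1-P_\ell$ or $1-P_{\ell'}$, contributes a factor $C\La^{-1/4}$. The remaining term vanishes for $\ell=\ell'$, since $a_0=0$. For $\ell\ne\ell'$, by \eqref{HS}, the square of its Hilbert--Schmidt norm is at most
$$C\|a_{\ell-\ell'}\|_{H^2}^2\,\Xi(t_\ell,t_{\ell'})\le C\|a_{\ell-\ell'}\|^2_{H^2}/R.$$
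The sum in \eqref{neu} is thus at most $CR^{-1/2}$.
\end{proof}

\subsection{The multiscale analysis.}
Let $\Lc_N(\sigma)$ be the restriction of $\Lc(\sigma)$ to $\ell^2(B_{3N},\mathcal E)$. Consider the condition:
\begin{itemize}
\item[(M$_N$)] the set of $\sigma\in[-N,N]$ where $\|\Lc_N(\sigma)^{-1}\|>N^{\tau_1}$ does not contain $0$, and is covered by $N^{n_1}$ intervals of length $\eps N^{-\tau_1}$.
\end{itemize}

\begin{proposition}\label{multi}
Assume \eqref{dio}, {\rm(C)}, and {\rm(M$_N$)} for all scales $\bar N<N\le N'$. Then $0$ is $N$-regular for all scales $N\le N'$.
\end{proposition}
\begin{proof}
We also prove by induction the following property, for scales $\bar N^{1/(2\tau)}/4\le N\le N'$.
\begin{itemize}
\item[($*$)] The $\sigma\in[-N,N]$ that are not $N$-regular are covered by $N^{n_1}$ intervals, each shorter than $\min\{|\om\cdot\ell|:0<|\ell|\le N^{n_1+1}\}$.
\end{itemize}

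Let $N\le\bar N$. At $\sigma=0$, A2 gives $|D_\ell|\ge c(\bar N)/\eps$ on $B_N$, so we can take $w=D^{-1}f$. For general $\sigma$, \eqref{neu2} applies on $B_{3N}$ with a large constant $\delta$, unless $\sigma$ is within $C\eps$ of one of the numbers $\pm\mu_j-\om\cdot\ell$. There are $CN^{n+3/2}$ relevant such numbers. This gives ($*$) for small $\eps$, again by A2.

Let $N>\bar N$. By \eqref{dio} and (M$_N$), it suffices to show that $\sigma\in[-N,N]$ is $N$-regular when $\|\Lc_N(\sigma)^{-1}\|\le N^{\tau_1}$. Let $m$ be the largest scale not exceeding $N^{1/(2\tau)}$, and put $\rho=m^\kappa/100$. Call $\ell\in B_{3N}$ \emph{good} if for $f$ supported at $\ell$ there is $w$, linear in $f$ and supported within $3m$ of $\ell$, with
$$|w|_0\le N^2|f|_0,\qquad|\Lc w-f|_0\le N^{-\tau}|f|_0.$$
The other sites of $B_{3N}$ are \emph{bad}. A \emph{cluster} is a maximal set of bad sites connected by steps of length at most $2\rho$.

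\smallskip
\noindent\emph{Clusters have diameter at most $N^{3/4}$.}
Let $m\le\La\le CN$ be dyadic. By Lemma \ref{high} and \eqref{neu2}, a bad site with energy in $[2\La/3,3\La]$ is within $\rho$ of a singular site. Hence a path of bad sites that starts at an energy in $[\La,2\La)$ has diameter at most $C\La^{0.7}$, as long as it avoids energies below $m$. In particular it cannot leave the range $[2\La/3,3\La]$. This settles the clusters with no site of energy at most $m$.

Call the sites of energy at most $m$ \emph{low}, and take a path of distinct bad sites containing a low one. The stretches without low sites start or end at energy below $2m$, so they have diameter at most $Cm^{0.7}$. Consecutive low sites on the path are therefore within $m$ of each other. At a low bad site, $\sigma+\om\cdot\ell$ is not $m$-regular. By ($*$) at scale $m$ and the pigeonhole principle, the path contains at most $m^{n_1}$ low sites. Its diameter is thus at most $Cm^{n_1+1}\le N^{3/4}$.

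\smallskip
\noindent\emph{Solving the equation.}
Let $f$ be supported in $B_\varrho$, with $\varrho\le2N$. Let $\mathcal U$ be the union of $B_\varrho$ and of the $\rho$-neighbourhoods of the clusters that meet $B_{\varrho+\rho}$. The ball of radius $\rho$ around any bad site lies entirely inside or entirely outside $\mathcal U$. Put $w'=\Lc_N^{-1}f$, extended by zero. Then $|w'|_0\le CN^{\tau_1+n/2}|f|_0$, and
$$\Lc\,1_{\mathcal U}w'-f=[K,1_{\mathcal U}]w'.$$
At the bad sites, and outside $B_{\varrho+2N^{3/4}}$, this commutator has total norm at most $C\rho^{-s}|w'|_0$. We correct it at the remaining sites, which are good. We obtain $w$ supported in $B_{\varrho+3N^{3/4}}$, with
$$|w|_0\le N^{\tau-1/2}|f|_0,\qquad|\Lc w-f|_0\le N^{-1}|f|_0.$$
The part of this error outside $B_{\varrho+4N^{3/4}}$ is at most $CN^{\tau-3s/4}|f|_0$, and we leave it uncorrected. We apply the same construction to the rest of the error. Starting from $\varrho=N$, after $S+1$ rounds we conclude that $\sigma$ is $N$-regular.
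\end{proof}

\begin{lemma}\label{uniform}
Suppose that $0$ is $N_j$-regular for all scales $N_j=4^j\le N$. Then there is a linear map $g\mapsto w$, with $w$ supported in $B_{3N}$, such that for $0\le q\le S-\tau-1$,
$$|w|_q\le C|g|_{q+\tau+1},\qquad|\Lc(0)w-g|_0\le|1_{B_N^c}g|_0+CN^{-S}|g|_0.$$
\end{lemma}
\begin{proof}
Put $g^0=g$. Let $w^j$ be the approximate solution at scale $N_j$ for the datum $1_{B_{N_j}}g^j$, and put $g^{j+1}=g^j-\Lc w^j$. For $i<j$, the support of $w^i$ lies in $B_{3N_j/4}$. Hence
$$|g^{j+1}|_0\le|1_{B^c_{N_j}}g|_0+N_j^{-S}|g^j|_0+CN_j^{-s}\sum_{i<j}N_i^\tau|g^i|_0.$$
It follows first that $|g^j|_0\le C|g|_0$, and then that $|g^{j+1}|_0\le|1_{B^c_{N_j}}g|_0+CN_j^{-S}|g|_0$. Since $|w^j|_q\le CN_j^{q+\tau}|g^j|_0$, the sum $w=\sum w^j$ has the required properties.
\end{proof}

\subsection{Measure estimate.}
\begin{lemma}\label{measure}
Fix $W$ and a scale $N>\bar N$. Let $K(I)$ be admissible and Borel on a Borel set $\D\subset[1,2]^n$. Assume that for $I,I'\in\D$,
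\begin{multline}\label{lipK}
\sum_\ell\Big((1+|\ell|)\|a_\ell(I)-a_\ell(I')\|_{H^2}+\eps^{-1}\|K'_\ell(I)-K'_\ell(I')\|\Big)\\\le C\big(|I-I'|+N^{-\tau_1}\big).
\end{multline}
Then for $I$ outside a subset of $\D$ of measure $C/N$, condition {\rm(M$_N$)} holds for every self-adjoint $K$ within $N^{-\tau_1}$ of $K(I)$ in operator norm.
\end{lemma}
\begin{proof}
The frequencies fill a box of size $\eps$. We foliate it by rays $\om=\alpha\bar\om$, with $|\alpha-1|\le C\eps$, and we write $\sigma=\alpha\bar\sigma$. Fix $\bar\om$ and $\bar\sigma$, with $|\bar\sigma|\le2N$. On $B_{3N}$,
$$\mathcal H(\alpha):=\eps\alpha^{-1}\Om^{-1/2}\Lc_N\Om^{-1/2}=d+(\alpha^{-1}-1)+\eps\alpha^{-1}\tilde K(\alpha),$$
where $\tilde K=\Om^{-1/2}K\Om^{-1/2}$ and $d$ is diagonal, with entries $1\pm(\bar\sigma+\bar\om\cdot\ell)/\mu_j$. Let $P$ be the projection on the entries with $|d|\le\eps^{1/2}$. Its rank is at most $CN^{n+3/2}$.

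We claim that, with $o(1)\to0$ as $\eps\to0$ uniformly in $N$,
\begin{equation}\label{small}
\eps\|P(\tilde K(\alpha)-\tilde K(\alpha'))P\|\le o(1)|\alpha-\alpha'|+C\eps N^{-\tau_1}.
\end{equation}
By \eqref{lipK}, this holds without the projections if $o(1)$ is replaced by $C$. The part $K'$ gains a factor $\eps$. Given $L$, the terms with $|\ell-\ell'|>L$, or with a mode $\mu_j>L$, gain a factor $1/L$. The terms with $\ell=\ell'$ vanish, since $a_0=0$. Any other term would give
$$|\bar\om\cdot(\ell-\ell')\pm\mu_j\pm\mu_k|\le2L\eps^{1/2},\qquad0<|\ell-\ell'|\le L,\quad\mu_j,\mu_k\le L,$$
with $j,k\notin\A$. For $\eps$ small depending on $L$, this contradicts A2. The claim follows.

The block of $\mathcal H$ on the range of $1-P$ has an inverse of norm at most $2\eps^{-1/2}$. Let $\mathcal S(\alpha)$ be the Schur complement on the range of $P$. There is $\mathcal Y(\alpha)=P+O(\eps^{1/2})$ with $P\mathcal Y=P$ and $\mathcal H\mathcal Y=\mathcal S$. Thus
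$$\mathcal S(\alpha)-\mathcal S(\alpha')=\mathcal Y(\alpha')^*\big(\mathcal H(\alpha)-\mathcal H(\alpha')\big)\mathcal Y(\alpha).$$
By \eqref{small}, for $\alpha<\alpha'$ this is at least $\frac12(\alpha'-\alpha)-C\eps N^{-\tau_1}$. The same lower bound holds for the decrease of each ordered eigenvalue of $\mathcal S$. Moreover $\|\Lc_N^{-1}\|\le C\eps\|\mathcal S^{-1}\|+1$. Hence the inequality
\begin{equation}\label{bad}
\|\Lc_N(\sigma)^{-1}\|>N^{\tau_1}/4
\end{equation}
holds only on a set of $\alpha$ of measure at most $C\eps N^{n+3/2-\tau_1}$. Taking $\bar\sigma=0$ settles the first part of (M$_N$).

Next, \eqref{bad} requires $|d|\le C\eps$ for some entry. This confines $\bar\sigma$ to a set of measure $C\eps N^{n+5/2}$. By Fubini's theorem and Markov's inequality, for $I$ outside a set of measure $C/N$, the $\sigma\in[-2N,2N]\cap\alpha[-2N,2N]$ satisfying \eqref{bad} have measure at most $C\eps N^{2n+5-\tau_1}$. The operator $\Lc_N(\sigma)$ is $\eps^{-1}$-Lipschitz in $\sigma$. So the $\sigma\in[-N,N]$ with $\|\Lc_N(\sigma)^{-1}\|>N^{\tau_1}/2$ are covered by $CN^{2n+5}\le N^{n_1}$ intervals of length $\eps N^{-\tau_1}$. The factor $1/2$ allows for the perturbation of $K$.
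\end{proof}

\subsection{Summing up.}
Let $u$ be even, of degree at most a scale $N\geq16$, with $\|u-u_0\|_{s+3}\le\eps^{3/2}$. Put $a=3(u^2-\av{u^2})$. Then
$$F'(u)h=\eps^{-1}(\dom^2+A)h+ah-6\av{uh}u.$$
We write the first two terms as a first order system, acting on functions $\mathbf h=(h,h')$ with values in $X^1\times X^{-1}$:
$$\LL\mathbf h=\eps^{-1}J\dom\mathbf h+(\eps^{-1}Ah+ah,\ \eps^{-1}h').$$
Transposes refer to the real bilinear pairing of $L^2(M)$, pointwise in $\theta$. For a scalar function $b(\theta)$,
\begin{equation}\label{id}
\LL(b\mathbf h)=b\,\LL\mathbf h+\eps^{-1}(\dom b)J\mathbf h,\qquad\mathbf g^T\LL\mathbf h=(\LL\mathbf g)^T\mathbf h+\eps^{-1}\dom(\mathbf g^TJ\mathbf h).
\end{equation}

Let $Z$ and $Y^0$ have the columns
$$Z_j=\partial_{\theta_j}(u,\dom u),\qquad Y_j^0=(\cos\theta_j\,\varphi_j,\ -\om_j\sin\theta_j\,\varphi_j).$$
Then $\LL Z_j=(\partial_{\theta_j}F(u),0)$ and $\LL Y^0_j=((c_jI_j+a)\cos\theta_j\,\varphi_j,0)$. The matrix $\Gamma=Z^TJY^0$ equals $\diag(\om_j\sqrt{I_j})+O(\eps)$. So $Y=Y^0\Gamma^{-1}$ satisfies
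$$Z^TJY=1,\qquad Y^TJY=0,\qquad\LL Y=O(1).$$
For $w\in\mathcal E$ put
$$\iota w=(\Om^{-1/2}w_1,\Om^{1/2}w_2),\qquad\lambda=Z^TJ\iota,\qquad\Psi=\iota-Y\lambda.$$
Then $\lambda=O(\eps)$, because $\Pi u_*=0$, and $Z^TJ\Psi=Y^TJ\Psi=0$. The frame $(Z,Y,\Psi)$ is $\eps$-close to the explicit frame at $u_*$, so it has a bounded inverse.

Using \eqref{id}, we find $\Psi^T\LL\Psi=\Lc(0)$, where $K=K(u)$ is given by \eqref{adm} with
\begin{equation}\label{Kp}
K'=-\lambda^T\lambda_1-\lambda_1^T\lambda+\lambda^TY^T(\LL Y)\lambda,\qquad\lambda_1=(\LL Y)^T\iota.
\end{equation}
The rows of $\lambda$ and $\lambda_1$ belong to $(X^2)^2$, because $u$ takes values in $X^3$ and $a\varphi_j$ in $X^1$. So $K(u)$ is admissible, and $K'=O(\eps)$.

\begin{proposition}\label{homo}
Assume \eqref{dio} and $|F(u)|_\nu\le N^{-S}$. Assume that $0$ is regular for $K(u)$ at all scales up to $16N$. Then there is a linear map $T$, from even functions of degree at most $3N$ to even functions of degree at most $64N$, such that
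$$\|Tf\|_q\le C|f|_{q+\nu}\quad(0\le q\le S/2),\qquad|F'(u)Tf-f|_0\le CN^{1-S}|f|_\nu.$$
\end{proposition}
\begin{proof}
Call a term \emph{negligible} if its norm of index $0$ is at most $CN^{-S}|f|_\nu$. By \eqref{dio}, $\eps\dom^{-1}$ is bounded on functions of zero average, with a loss of $n$ derivatives.

The matrix $\Theta=Z^TJZ$ is odd in $\theta$, and $\eps^{-1}\dom\Theta=Z^T\LL Z-(\LL Z)^TZ$. Hence $|\Theta|_0\le CN^{-S}$. Put $\mathbf f=(f,0)$. The function $Z^T\mathbf f$ is odd too. We define in turn:
\begin{itemize}
\item $b=\eps\dom^{-1}(Z^T\mathbf f)$, which has degree at most $4N$;
\item $w$, by Lemma \ref{uniform} at scale $16N$, with $g=\Psi^T(\mathbf f-(\LL Y)b)$;
\item $\gamma=Y^T\mathbf f-(\LL Y)^T(Yb+\Psi w)$ and $\zeta=-\eps\dom^{-1}(\gamma-\av\gamma)$;
\item $\mathbf h=Z\zeta+Yb+\Psi w$.
\end{itemize}
All coefficients are bounded in the norms of index $s$. So the part of $g$ outside $B_{16N}$, and the part of $\mathbf h$ outside $B_{60N}$, are negligible. Also $|\mathbf h|_{q+2}\le C|f|_{q+\nu}$ for $q\le S/2$.

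By \eqref{id}, the error $\mathbf e=\mathbf f+JZ\av\gamma-\LL\mathbf h$ satisfies
$$\mathbf e=\mathbf f-\LL(Yb+\Psi w)+JZ\gamma-(\LL Z)\zeta.$$
Up to terms containing $\LL Z$, which are negligible, we have
$$Z^T\mathbf e=\Theta\gamma,\qquad Y^T\mathbf e=0,\qquad\Psi^T\mathbf e=g-\Lc(0)w.$$
So $\mathbf e$ is negligible.

We now truncate $\mathbf h$ to $B_{64N}$. This costs only a commutator with $a$, which is negligible. We eliminate $h'$ and take even parts. We obtain an even $h$ with
\begin{equation}\label{part}
F'(u)h=f+g_*+e,\qquad g_*=2\operatorname{Re}\av\gamma\cdot\nabla_\theta\dom u-6\av{uh}u.
\end{equation}
Here $e$ has degree at most $66N$ and $|e|_0\le CN^{1-S}|f|_\nu$. Solving \eqref{part} for $Ah$ gives $\|h\|_q\le C|f|_{q+\nu}$.

It remains to remove $g_*$. Put $g_0=2\operatorname{Re}\av\gamma\cdot\nabla_\theta\dom u_*-6\av{uh}u_*$, which has degree at most one, and put $T_1f=h-T_0g_0$. By Lemma \ref{first},
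$$F'(u)T_1f=f+E_1f+e,\qquad|E_1f|_q\le C\eps|f|_\nu\quad(q\le S),$$
and $E_1f$ has degree at most $3N$. We take $T=T_1(1+E_1)^{-1}$.
\end{proof}

\section{Proof of the KAM Theorem.}

\subsection{Dependence on the parameters.}
We recover Lipschitz bounds from the equation itself, so that we need not follow them through the iteration.

\begin{lemma}\label{lip}
Let $u$ and $u'$ be even, of degree at most $N$, and attached to the parameters $(I,W)$ and $(I',W')$. Assume that each satisfies, for its own parameters,
$$\|u-u_0\|_S\le C\eps^2,\qquad|F(u)|_S\le C\eps^2N^{-S}.$$
Assume that Proposition \ref{homo} applies at $u$. Put
$$h=(u-u_0)-(u'-u_0'),\qquad\delta=|I-I'|+\eps^{-1}\|W-W'\|_{H^r}.$$
Then $\|h\|_{r+4}\le C\eps^2(\delta+N^{-S/2})$.
\end{lemma}
\begin{proof}
We may assume that $\delta\le1$. Put $y'=u'-u_0'$. Let $g$ be the change in $F(u_0+y')$ when the parameters pass from $(I,W)$ to $(I',W')$, with $y'$ fixed. By Lemma \ref{first}, and since $y'=O(\eps^2)$, we have $|g|_{S-2}\le C\eps^2\delta$. Subtracting the two equations gives
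$$|F'(u)h-g|_0\le C[h]_0^2+C\eps^2N^{-S}.$$
Put $x=\eps^{-2}[h]_0^2+N^{1-S}\le1$ and $h^1=h-Tg$. Then
$$|F'(u)h^1|_0\le C\eps^2x,\qquad\|h^1\|_{S/2}\le C\eps^2.$$
The operator $F'(u)$ is symmetric in $L^2(\T^n\times M)$. We test $F'(u)h^1$ against $Tf$, where $f=f_\ell\cos(\ell\cdot\theta)$, $f_\ell\in X^{-1}$ and $|\ell|\le N$. This gives
$$\|h^1_\ell\|_{X^1}\le C\eps^2x(1+|\ell|)^\nu\qquad(|\ell|\le N).$$
We use this bound for $|\ell|\le x^{-2/S}$, and the bound on $\|h^1\|_{S/2}$ for the other $\ell\in B_N$. Since $h$ has degree at most $N$, we get
$$[h]_{r+6}\le C\eps^2(\delta+x^{3/4})\le C\eps^2(\delta+N^{-S/2})+C\eps^{1/2}[h]_0^{3/2}.$$
The last term is absorbed on the left. Solving the difference of the two equations for $Ah$ gives the bound on $\|h\|_{r+4}$.
\end{proof}

\subsection{Iterative lemma.}
Fix a large scale $N_0$, independent of $\bar N\ge16N_0$, and put $N_k=64^kN_0$. For fixed $W$, let $\D_0$ be the set of $I$ satisfying \eqref{dio} and (C).

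\begin{lemma}\label{iter}
For small $\eps$ there are Borel sets $\D_0\supset\D_1\supset\cdots$ and even functions $u_k$ of degree at most $N_k$, defined for $I\in\D_k$, such that:
\begin{itemize}
\item[(i)] $|F(u_k)|_0\le C\eps^2\prod_{j<k}N_j^{-1}$;
\item[(ii)] $\|u_k-u_{k-1}\|_q\le C_q\eps^2N_k^{-q}$ for every $q$ and $k\geq1$;
\item[(iii)] Proposition \ref{homo} applies at $u_k$, with $N=N_k$;
\item[(iv)] $\meas(\D_0\setminus\D_k)\le C/\bar N$.
\end{itemize}
\end{lemma}
\begin{proof}
For $k=0$ this follows from Lemma \ref{first} and Proposition \ref{multi}. Assume the lemma up to step $k$, and put
$$u_{k+1}=u_k-TF(u_k).$$
The function $F(u_k)$ has degree at most $3N_k$. With $\eps_k=|F(u_k)|_0$, Proposition \ref{homo} gives
$$\eps_{k+1}\le CN_k^{1+\nu-S}\eps_k+CN_k^{2\nu}\eps_k^2\le\eps_k/N_k$$
for $N_0$ large and $\eps$ small. This is (i). The product in (i) decays faster than any power of $N_k$. This gives (ii), and also the bounds on $u_{k+1}-u_0$ and $F(u_{k+1})$ required in Proposition \ref{homo} and Lemma \ref{lip}.

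Now consider the scales $N>\bar N$ with $16N_k<N\le16N_{k+1}$. By Lemmas \ref{first} and \ref{lip}, and by \eqref{Kp}, the family $K(u_k)$ satisfies \eqref{lipK} on $\D_k$. The factor $\eps$ for $K'$ comes from $\lambda$, whose size and variation are both $O(\eps)$. We obtain $\D_{k+1}$ by removing the sets given by Lemma \ref{measure} at these scales. Summing $C/N$ over all scales $N>\bar N$ gives (iv).

For each scale $\bar N<N\le16N_{k+1}$, (ii) shows that $K(u_{k+1})$ is within $N^{-\tau_1}$ of the operator used for the exclusion at that scale. So (M$_N$) holds for $K(u_{k+1})$, and Proposition \ref{multi} gives (iii). Every choice made in Section 5 can be fixed by countably many Borel conditions, so all sets and maps are Borel.
\end{proof}

\subsection{Passage to the limit and proof of Theorem \ref{main}.}
For $I\in\bigcap_k\D_k$, the sequence $u_k$ converges in every norm $\|\cdot\|_q$ to an even solution $u$ of \eqref{F}, with $\|u-u_0\|_q\le C_q\eps^2$. The measure of the excluded set tends to $0$ as $\bar N\to\infty$, uniformly in $W$. We let $\bar N\to\infty$ sufficiently slowly as $\eps\to0$.

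By Lemma \ref{lip} with $k\to\infty$, and by Lemma \ref{first}, the map $(I,W)\mapsto u$ is Lipschitz for $\|\cdot\|_{r+4}$, uniformly in $\eps$. It therefore extends to the closure $\mathcal G_\eps$ of its domain. The equation, the bounds on $u$ and \eqref{dio} persist there.

Finally we apply elliptic regularity to
$$\Delta^2u=-\dom^2u-Wu-\eps\mathcal N(u),$$
to the difference of two such equations, and to the equation for $u-u_*$. Each application gains four derivatives in $x$, up to order $r+4$, and uses two derivatives in $\theta$. This gives $u\in C^\infty(\T^n,H^{r+4})$, together with the stated estimates in $C^0(\T^n,H^{r+4})$. Theorem \ref{main} is proved.\qed

\end{document}
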